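\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newenvironment{proof}{\noindent{\bf Proof:~~}}{\hspace*{\fill}$\Box$\par\medskip}

\newcommand{\E}{\mathbb E}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Rev}{\mathrm{Rev}}

\begin{document}
\title{Truthfulness via Parallel Markets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a universally truthful $O(\log\log m)$-approximation mechanism for combinatorial auctions with $m$ items and subadditive bidders. It runs in polynomial time with value and demand queries. We also prove that the best ratio attainable by maximal-in-distributional-range mechanisms with polynomial communication is $\Theta(\frac{\log m}{\log\log m})$.
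\end{abstract}

\section{Introduction}

In a combinatorial auction a set $M$ of $m$ items is to be divided among $n$ bidders. Bidder $i$ privately holds a valuation $v_i:2^M\rightarrow\mathbb R_{\geq 0}$ that is non-decreasing and has $v_i(\emptyset)=0$. In this note all valuations are \emph{subadditive}, meaning that $v_i(S\cup S')\leq v_i(S)+v_i(S')$ for all bundles $S,S'$. This class includes the XOS valuations (maxima of additive valuations), which in turn include the submodular ones. We seek disjoint bundles $S_1,\ldots,S_n$ whose welfare $\sum_i v_i(S_i)$ is close to the optimum, $\OPT$, using communication polynomial in $n$ and $m$. The two standard ways of accessing a valuation are a \emph{value query}, which returns $v_i(S)$, and a \emph{demand query}, which names a price $p(j)\in[0,\infty]$ for every item and returns a bundle maximizing the profit $v_i(S)-\sum_{j\in S}p(j)$.

Without incentives, the best possible approximation ratio is $2$ \cite{F06,DNS05}. The best deterministic truthful mechanism known has ratio $O(\sqrt{m/\log m})$ \cite{QW24}, and randomization helps considerably. A randomized mechanism is \emph{universally truthful} if it is truthful for every outcome of its coins. It is \emph{truthful in expectation}, a weaker property, if no bidder can raise his expected profit by lying. Dobzinski \cite{D07} gave a universally truthful $O(\log m\log\log m)$-approximation. Dobzinski, Fu and Kleinberg \cite{DFK10} obtained $O(\frac{\log m}{\log\log m})$ with truthfulness in expectation. Assadi, Kesselheim and Singla \cite{AKS21} then gave a universally truthful $O((\log\log m)^3)$-approximation, which to our knowledge is the best previous bound under either notion. They asked whether the ratio can be lowered to $O(\log\log m)$. For the smaller class of XOS valuations, a sequence of improvements \cite{DNS06,KV12,D16,AS19,AKS21} recently reached this ratio in the work of Rubinstein and Singla \cite{RS26}.

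We obtain the ratio $O(\log\log m)$ for all subadditive valuations (Theorem \ref{thm-main}). Our mechanism is universally truthful and runs in polynomial time. It approaches each bidder once, with either one value query or $O(\log\log m)$ demand queries. Thus, besides improving the ratio of \cite{DFK10} exponentially, it has the stronger incentive property and needs only standard queries.

Our second result concerns the method of \cite{DFK10}. Their mechanism is \emph{maximal in distributional range} (MIDR) \cite{DD09}: it maximizes the expected welfare exactly over a set of distributions that is fixed in advance. They asked whether a truthful-in-expectation mechanism can have a constant ratio, and proposed ruling this out for MIDR mechanisms as a first step. We show that MIDR mechanisms with polynomial communication have ratio $\Omega(\frac{\log m}{\log\log m})$ (Theorem \ref{thm-midr}), so their mechanism is optimal in its class up to a constant factor. The closest earlier lower bounds concern deterministic ranges \cite{DN07,QW24} or mechanisms that use only value queries \cite{DV11}.

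The outline of our mechanism comes from earlier work. As in \cite{DNS06,D07}, a random sample of the bidders narrows the price of an item down to $O(\log m)$ candidates. As in \cite{AS19,AKS21}, the other bidders are split into $T=O(\log\log m)$ groups, which take part in successive fixed-price auctions, and each item adjusts its price according to whether it was sold. Rubinstein and Singla \cite{RS26} replaced the binary search of \cite{AKS21} by a separate online learner for each item, so that the price of an item is useful in a typical round, and not just in one round. We do the same with a simpler learner, the weighted median rule familiar from searching with lies \cite{RMKWS80} and from the weighted majority algorithm \cite{LW94}. Selling virtual copies of an item in order to learn its price also appears in \cite{KV12}.

For subadditive bidders this outline loses a factor of $T$ twice. One loss comes from serving only one group. The other arises because subadditivity bounds the value of a bundle only by the \emph{sum} of the values of pieces that cover all of it, and it may take the leftovers of $\Theta(T)$ rounds to cover a bundle. Our new idea removes the first loss without increasing the second. We run $\Theta(T)$ markets in parallel, serve every group in every market, and implement one market at random. In each round an item is offered in only one market. We choose that market so that, along \emph{every diagonal} of the table of rounds and markets, \emph{every} item is at some point left unsold at a low price. Feasibility is then checked market by market, while subadditivity is applied diagonal by diagonal.

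We do not settle whether a constant ratio is possible, either with universal truthfulness or with truthfulness in expectation. By Theorem \ref{thm-midr}, a mechanism that achieves it with polynomial communication cannot be MIDR.

\section{The Mechanism}

Logarithms are in base $2$. For a vector $p$ indexed by items we write $p(S)=\sum_{j\in S}p(j)$. Set
\[
L=\lceil\log m\rceil+2,\qquad W=\lceil 10\log L\rceil,\qquad T=3W.
\]
Since $1.08^{10}>2$, we have $L\leq 1.08^W$.

\subsection{The Markets}

There are $T$ \emph{rounds}, $W$ \emph{markets} indexed by the integers modulo $W$, and $L$ price \emph{levels} $1,\ldots,L$. Each market has its own copy of every item. For $d\in\mathbb Z_W$, \emph{diagonal} $d$ consists of the pairs (round $t$, market $d+t$) for $t=1,\ldots,T$. Every pair of a round and a market lies on exactly one diagonal, and every diagonal visits every market exactly three times.

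In this subsection we follow a single item. We make no assumption on what determines whether an offer results in a sale.

\begin{definition}[the offering rule]\label{def-rule}
The item keeps a \emph{weight} $y(\ell)$ for each level $\ell$, initially $1$, and a \emph{record} $r(d)$ for each diagonal $d$, initially $\infty$. If at the start of round $t$ all weights are zero, or the item has been sold in all markets, it is not offered. Otherwise it is offered at one level $\lambda$ and in one market $w$:
\begin{itemize}
\item $\lambda$ is the smallest level with $\sum_{\ell\leq\lambda}y(\ell)\geq\frac12\sum_{\ell}y(\ell)$.
\item $w$ maximizes $r(w-t)$ among the markets in which the item has not been sold, with ties broken in a fixed order.
\end{itemize}
If the item is sold, the weights of all levels $\ell\leq\lambda$ are set to $0$. If it is not sold, the weights of all levels $\ell\geq\lambda$ are multiplied by $\frac56$, and $r(w-t)$ is replaced by $\min\{r(w-t),\lambda\}$.
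\end{definition}

\begin{definition}
The \emph{threshold} $h$ of the item is one more than the highest level at which it is sold during the $T$ rounds, or $1$ if it is never sold. A round is \emph{good} for the item if the item is offered in that round at a level at most $h$ and is not sold.
\end{definition}

The threshold is determined only after the last round, so the rule cannot always tell whether the current round is good. We first count the good rounds and then show that they reach every diagonal.

\begin{lemma}\label{lem-count}
Suppose that the item is never sold at level $L$, and let $s$ be the number of times it is sold. Then it is offered in every round, and at least $3s+W$ rounds are good for it.
\end{lemma}
\begin{proof}
The total weight starts at $L$. When the item is offered at level $\lambda$, the levels $\ell\leq\lambda$ hold at least half of the total weight, and so do the levels $\ell\geq\lambda$. Hence a sale multiplies the total weight by at most $\frac12$, and an offer without a sale multiplies it by at most $\frac{11}{12}$.

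The weight of level $L$ never drops below $(5/6)^T$. Therefore $(5/6)^T\leq L2^{-s}$, and
\[
2^s\leq L\,(6/5)^{3W}\leq(1.08\cdot1.728)^W<2^W.
\]
So $s<W$. At all times some weight is positive and some market still has its copy, and thus the item is offered in every round.

Let $g$ be the number of good rounds. We have $h\leq L$, and the final weight of level $h$ is exactly $(5/6)^g$. Comparing it with the final total weight gives
\[
\left(\frac56\right)^g\leq L\left(\frac12\right)^s\left(\frac{11}{12}\right)^{T-s}
\leq\left(\frac6{11}\right)^s\left(1.08\cdot\frac{11^3}{12^3}\right)^W
\leq\left(\frac56\right)^{3s+W},
\]
where the last step uses $\frac6{11}\leq(\frac56)^3$ and $1.08\cdot\frac{1331}{1728}\leq\frac56$. Hence $g\geq3s+W$.
\end{proof}

\begin{lemma}\label{lem-cover}
Suppose that the item is never sold at level $L$. Then for every diagonal $d$ there is a good round $t$ in which the item is offered in market $d+t$.
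\end{lemma}
\begin{proof}
Call a diagonal \emph{covered} once its record is at most $h$. This happens exactly when the item has been offered on that diagonal in a good round, and a covered diagonal stays covered. Assume that diagonal $d$ is never covered.

The item is sold in $s$ markets, and diagonal $d$ visits these markets in $3s$ rounds. By Lemma \ref{lem-count}, there are at least $W$ good rounds $t$ in which market $d+t$ is not one of them. In each such round the rule may choose market $d+t$, so the diagonal on which it does offer the item has a record of at least $r(d)>h$. That diagonal is therefore uncovered before the round, and it is covered after the round because the round is good. Thus $W$ different diagonals become covered. There are only $W$ diagonals, so $d$ is one of them, a contradiction.
\end{proof}

\subsection{The Algorithm}

\begin{enumerate}
\item\label{step-grand} With probability $\frac12$, sell $M$ as one bundle in a second-price auction among all bidders, and stop.

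\item Independently give each bidder $i$ a label $t_i$, which equals $0$ with probability $\frac12$ and each of $1,\ldots,T$ with probability $\frac1{2T}$. Independently choose a uniformly random market $w^*$.

\item Let $\psi$ be the maximum of $v_i(M)$ over the bidders with label $0$, or $0$ if there are none. The price of level $\ell$ is $2^{\ell-1}\psi/m$.

\item\label{step-rounds} For $t=1,\ldots,T$:
\begin{enumerate}
\item Each item chooses a level and a market by Definition \ref{def-rule}. Let $M_{t,w}$ be the set of items offered in market $w$, and let $p_t(j)$ be the price of the level chosen by item $j$.
\item Approach the bidders with label $t$ in order of index. For each market $w$, ask the current bidder $i$ for a most profitable bundle $S_{i,w}$, at prices $p_t$, among the items of $M_{t,w}$ that are still unsold in $w$. Mark the items of $S_{i,w}$ as sold in $w$.
\item Each item updates its weights and records.
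\end{enumerate}

\item Each bidder $i$ with $t_i\geq1$ receives $S_{i,w^*}$ and pays $p_{t_i}(S_{i,w^*})$. The bidders with label $0$ receive nothing and pay nothing.
\end{enumerate}

Each question in Step \ref{step-rounds} is a demand query in which the unavailable items have infinite price. A bidder may break ties by any fixed rule.

\begin{lemma}\label{lem-truthful}
The mechanism outputs a feasible allocation and is universally truthful. It runs in polynomial time and asks each bidder either one value query or $W$ demand queries.
\end{lemma}
\begin{proof}
An item is sold at most once in each market, so the bundles $S_{i,w^*}$ are disjoint. The bounds on time and queries are immediate from the description.

Fix all the coins. The second-price auction is truthful, and a bidder with label $0$ cannot affect his outcome. For any other bidder, the items available to him in market $w^*$ and their prices are determined before he is asked anything. His outcome depends only on his answer for that market, and the truthful answer maximizes his profit.
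\end{proof}

We turn to the welfare. Fix an optimal allocation $(O_1,\ldots,O_n)$. Let $i^*$ be a bidder who maximizes $v_i(M)$, and let $V=v_{i^*}(M)$. We may assume that $V>0$. Let $\mathcal E$ be the event that the mechanism passes Step \ref{step-grand} and $t_{i^*}=0$. It has probability $\frac14$, and we write $\E_{\mathcal E}$ for expectation conditioned on it. The conditioning does not change the joint distribution of $w^*$ and the other labels.

Under $\mathcal E$ we have $\psi=V$, so the price of level $L$ is at least $2V$. A bundle containing an item at this price has negative profit. Hence no item is sold at level $L$, and Lemma \ref{lem-cover} applies to every item. Let $\theta(j)$ be the price of the threshold level of item $j$. Denote the total payment by $\Rev$ and the profit of bidder $i$ by $U_i$. The next two lemmas show that high thresholds yield revenue and low thresholds yield profit.

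\begin{lemma}\label{lem-revenue}
$\E_{\mathcal E}[\theta(M)]\leq V+2W\cdot\E_{\mathcal E}[\Rev]$.
\end{lemma}
\begin{proof}
Fix the labels. This determines all of Step \ref{step-rounds}, which does not use $w^*$. If item $j$ is never sold then $\theta(j)=V/m$. Otherwise $j$ is sold at price $\theta(j)/2$ in some market, and this market is $w^*$ with probability $1/W$. In both cases $\theta(j)$ is at most $V/m$ plus $2W$ times the expected payment for $j$. Sum over the items and average over the labels.
\end{proof}

\begin{lemma}\label{lem-profit}
For every bidder $i\neq i^*$, we have $v_i(O_i)\leq 2T\cdot\E_{\mathcal E}[U_i]+2\,\E_{\mathcal E}[\theta(O_i)]$.
\end{lemma}
\begin{proof}
Condition on $\mathcal E$ and fix the labels of all bidders except $i$. For $t\geq1$, let $u(t,w)$ be the profit of bidder $i$ when $t_i=t$ and $w^*=w$. His expected profit given the fixed labels is
\[
\bar u=\frac1{2TW}\sum_{t=1}^T\sum_{w\in\mathbb Z_W}u(t,w).
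\]
Call the run with $t_i=0$ the \emph{reference run}. Let $p_t^0$ and $\theta^0$ be its prices and threshold prices, and let $R_{t,w}$ be the set of items that it offers in market $w$ in round $t$ and does not sell in that round.

We have $\psi=V$ regardless of $t_i$. So the run with $t_i=t$ agrees with the reference run throughout Step \ref{step-rounds} until bidder $i$ is approached. At that moment all of $R_{t,w}$ is available to him in market $w$ at prices $p^0_t$. Therefore
\begin{equation}\label{eq-option}
u(t,w)\geq v_i(X)-p_t^0(X)\qquad\text{for every }X\subseteq R_{t,w}.
\end{equation}

Fix a diagonal $d$. By Lemma \ref{lem-cover}, applied to the reference run, every item $j$ has a round $t$ with $j\in R_{t,d+t}$ and $p_t^0(j)\leq\theta^0(j)$. Choosing one such round for each item partitions $O_i$ into sets $X_1,\ldots,X_T$ with $X_t\subseteq R_{t,d+t}$. By (\ref{eq-option}) and subadditivity,
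\[
\sum_{t=1}^Tu(t,d+t)\geq\sum_{t=1}^T\bigl(v_i(X_t)-\theta^0(X_t)\bigr)\geq v_i(O_i)-\theta^0(O_i).
\]
Averaging over the $W$ diagonals gives $2T\bar u\geq v_i(O_i)-\theta^0(O_i)$.

Now average over the labels of the other bidders. The average of $\bar u$ is $\E_{\mathcal E}[U_i]$. The average of $\theta^0(O_i)$ is $\E_{\mathcal E}[\theta(O_i)\mid t_i=0]$, which is at most $2\,\E_{\mathcal E}[\theta(O_i)]$ because $\theta$ is nonnegative and $t_i=0$ with probability $\frac12$.
\end{proof}

Combining the lemmas gives our main result.

\begin{theorem}\label{thm-main}
Combinatorial auctions with subadditive bidders admit a universally truthful mechanism whose expected welfare is at least $\OPT/(8T)$, where $T=O(\log\log m)$. The mechanism runs in polynomial time and makes $O(n\log\log m)$ value and demand queries.
\end{theorem}
\begin{proof}
By Lemma \ref{lem-truthful} it remains to bound the welfare. Let $Z=\E_{\mathcal E}[\Rev+\sum_iU_i]$ be the expected welfare given $\mathcal E$. Summing Lemma \ref{lem-profit} over $i\neq i^*$ and applying Lemma \ref{lem-revenue},
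\[
\OPT-V\leq\sum_{i\neq i^*}v_i(O_i)\leq2T\sum_{i\neq i^*}\E_{\mathcal E}[U_i]+2V+4W\cdot\E_{\mathcal E}[\Rev]\leq2V+2TZ.
\]
The second-price auction has welfare $V$. So the expected welfare of the mechanism is at least $\frac V2+\frac Z4\geq\frac{3V+2TZ}{8T}\geq\frac{\OPT}{8T}$.
\end{proof}

\section{The Lower Bound for MIDR Mechanisms}

Let $A$ be an MIDR mechanism, let $A(v)$ be its random allocation on the profile $v=(v_1,\ldots,v_n)$, and let $F(v)$ be the expected welfare of this allocation. The only consequence of the MIDR property that we use is that, for all subadditive profiles $v$ and $v'$,
\begin{equation}\label{eq-midr}
F(v)\geq\E_{(S_1,\ldots,S_n)\sim A(v')}\Bigl[\sum_iv_i(S_i)\Bigr].
\end{equation}
In particular, $F$ does not decrease when the valuations increase pointwise. The range in \cite{DFK10} contains distributions over infeasible allocations. Their mechanism still satisfies (\ref{eq-midr}), because each bidder's bundle is distributed as in the best member of the range.

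Throughout this section $m$ is sufficiently large, and
\[
k=\left\lfloor\frac{\log m}{4\log\log m}\right\rfloor,\qquad n=4k^2,\qquad\mu=\frac m{n^k},\qquad B=2^{\lfloor m^{1/3}\rfloor}.
\]
Since $n\leq\log^2m$, we have $\mu\geq\sqrt m$. We assume that $A$ has approximation ratio at most $k/6$ for $n$ subadditive bidders, and show that estimating $F$ solves set disjointness. Encoding disjointness by random partitions is an idea of Nisan \cite{N02}, and adding a constant to make a valuation subadditive is taken from \cite{DNS05}. What we add is a test that many bidders can pass together only if their inputs intersect, and a choice of scale at which $F$ detects the outcome of this test.

\subsection{The Valuations}

Consider a list of $N$ partitions $P^a=(P^a_1,\ldots,P^a_n)$ of $M$, indexed by $a\in[N]=\{1,\ldots,N\}$. For $X\subseteq[N]$, define a profile $u^X$ by $u_i^X(\emptyset)=0$ and
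\[
u^X_i(S)=1+\frac{kn}m\max_{a\in X}|S\cap P^a_i|\qquad\text{for }S\neq\emptyset,
\]
where an empty maximum is $0$. These valuations are non-decreasing and subadditive. Every allocation has welfare at most $n(k+1)$. If $X\neq\emptyset$, then any partition $P^a$ with $a\in X$ has welfare at least $kn$, so the approximation guarantee gives
\begin{equation}\label{eq-approx}
F(u^X)\geq6n.
\end{equation}
We will take $N$ to be a multiple of $B$ and split $[N]$ into consecutive \emph{blocks} $X_1,\ldots,X_B$ of equal size. Partitions count as different when their indices are different.

\begin{definition}
A bundle $S$ is \emph{$(i,b)$-spread} if there is an index $a\in X_b$ such that
\[
|S\cap P^a_i\cap Q_1\cap\cdots\cap Q_{k-1}|>2\mu/k
\]
whenever $Q_1,\ldots,Q_{k-1}$ are parts of $k-1$ different partitions with indices outside $X_b$.
\end{definition}

A spread bundle is nonempty, and each of its supersets is spread.

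\begin{lemma}\label{lem-partitions}
There are a list of partitions and a set $G\subseteq[B]$ with $|G|\geq B/2$ such that:
\begin{enumerate}
\item[(a)] Any $k$ parts taken from $k$ different partitions have at most $2\mu$ items in common.
\item[(b)] For each $b\in G$, we have $F(u^{X_b})\geq F(u^{[N]})-4$.
\item[(c)] For each $b\in G$, the expected number of bidders $i$ who receive an $(i,b)$-spread bundle in $A(u^{X_b})$ is at least $2k-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
In a random partition, each item is placed independently in a uniformly random part. Let $f(q)$ be the expectation of $F(u^{[q]})$ over $q$ independent random partitions. The function $f$ is non-decreasing and takes values in $[0,n(k+1)]$. Hence $f(B^{z+1})-f(B^z)\leq1$ for some integer $0\leq z<n(k+1)$. Take $N=B^{z+1}$ independent random partitions, so that each block has size $B^z$. Put
\[
\varepsilon=(nN)^ke^{-\mu/(2k)}.
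\]
Since $\log N\leq n(k+1)m^{1/3}$ and $\mu\geq\sqrt m$, we have $n\varepsilon=o(1)$.

The size of an intersection in (a) is binomial with mean $\mu$. By the Chernoff bound it exceeds $2\mu$ with probability at most $e^{-\mu/3}$. By the union bound, (a) fails with probability at most $\varepsilon$.

Fix a block $b$. The difference $F(u^{[N]})-F(u^{X_b})$ is nonnegative and has expectation at most $1$. So it exceeds $4$ with probability at most $\frac14$.

Let $(S_1,\ldots,S_n)$ be drawn from $A(u^{X_b})$. Call bidder $i$ \emph{rich} if $|S_i\cap P_i^a|\geq\frac{4m}{kn}$ for some $a\in X_b$. The profile $u^{X_b}$ involves only the partitions of block $b$. Therefore, after conditioning on these partitions and on the allocation, the other partitions are still independent and uniform. For a rich bidder $i$, fix an index $a$ as above. Each intersection $S_i\cap P_i^a\cap Q_1\cap\cdots\cap Q_{k-1}$ then has binomial size with mean at least $4\mu/k$. By the Chernoff bound, its size is at most $2\mu/k$ with probability at most $e^{-\mu/(2k)}$. So $S_i$ fails to be $(i,b)$-spread with probability at most $\varepsilon$. Let $e_b$ be the expected number of rich bidders $i$ whose bundle is not $(i,b)$-spread, given all the partitions. We have shown that $\E[e_b]\leq n\varepsilon$, and hence $\Pr[e_b>1]=o(1)$.

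Let $G$ be the set of blocks with $F(u^{[N]})-F(u^{X_b})\leq4$ and $e_b\leq1$. Each block lies outside $G$ with probability at most $\frac14+o(1)$. By Markov's inequality, $|G|\geq B/2$ with probability at least $\frac12-o(1)$. Fix partitions for which this and (a) both hold. Then (b) holds by the definition of $G$.

To prove (c), split any part into $n^{k-1}$ pieces according to $k-1$ other partitions. By (a), the part has at most $2\mu n^{k-1}=2m/n$ items. Thus under $u^{X_b}$ every bidder has value at most $1+2k$, and a bidder who is not rich has value at most $5$. If $\rho$ is the expected number of rich bidders, then (\ref{eq-approx}) gives $6n\leq5n+2k\rho$. Hence $\rho\geq\frac n{2k}=2k$, and (c) follows because $e_b\leq1$.
\end{proof}

\subsection{The Reduction}

We use the following bound for multi-party set disjointness.

\begin{proposition}[\cite{CKS03}]\label{prop-disj}
Suppose that each of $n$ players holds a subset of a ground set $G$, and that the subsets are promised either to be pairwise disjoint or to have an element common to all of them. A randomized protocol that distinguishes the two cases with error at most $\frac13$ must communicate $\Omega(\frac{|G|}{n\log n})$ bits, even if every message is seen by all players.
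\end{proposition}

Fix the partitions and the set $G$ of Lemma \ref{lem-partitions}, and let $F^*=F(u^{[N]})$. A player $i$ who holds $Y_i\subseteq G$ sets $X(i)=\bigcup_{b\in Y_i}X_b$ and forms the valuation
\[
v_i(S)=u_i^{X(i)}(S)+\beta_i(S).
\]
Here the \emph{bonus} $\beta_i(S)$ is $1$ if $S$ is $(i,b)$-spread for some $b\in Y_i$, and $0$ otherwise. This valuation is the sum of an XOS valuation and a non-decreasing function that is $0$ on the empty set and $1$ or $2$ on every other set. Both summands are subadditive, so $v_i$ is subadditive.

\begin{lemma}\label{lem-gap}
If the sets $Y_i$ have a common element, then $F(v)\geq F^*+2k-5$. If they are pairwise disjoint, then $F(v)\leq F^*+k-1$.
\end{lemma}
\begin{proof}
Suppose that $b$ is a common element. Then $v_i\geq u_i^{X_b}+\beta_i$ for every $i$. Applying (\ref{eq-midr}) with $v'=u^{X_b}$, and then parts (c) and (b) of Lemma \ref{lem-partitions}, gives
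\[
F(v)\geq F(u^{X_b})+2k-1\geq F^*+2k-5.
\]

Now suppose that the sets are pairwise disjoint, and that some allocation gives the bonus to $k$ bidders $i_1,\ldots,i_k$. The indices $a_1,\ldots,a_k$ witnessing that their bundles are spread lie in $k$ different blocks. So each of these bidders holds more than $2\mu/k$ items of $P_{i_1}^{a_1}\cap\cdots\cap P_{i_k}^{a_k}$. Their bundles are disjoint, which contradicts part (a). Hence the welfare of any allocation under $v$ exceeds its welfare under $u^{[N]}$ by at most $k-1$. By (\ref{eq-midr}), the expected welfare of $A(v)$ under $u^{[N]}$ is at most $F^*$, and the second claim follows.
\end{proof}

\begin{theorem}\label{thm-midr}
Let $m$ be sufficiently large and let $k=\lfloor\frac{\log m}{4\log\log m}\rfloor$. Every MIDR mechanism for $4k^2$ subadditive bidders with approximation ratio at most $k/6$ communicates $2^{\Omega(m^{1/3})}$ bits. Consequently, the best ratio of an MIDR mechanism with polynomial communication is $\Theta(\frac{\log m}{\log\log m})$.
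\end{theorem}
\begin{proof}
Suppose that $A$ communicates at most $C$ bits. The partitions, the set $G$ and the number $F^*$ do not depend on the sets $Y_i$, so they can be built into a protocol. The players run $A(v)$ independently $3n^2(k+2)^2$ times. After each run, every player announces his value for his bundle, which takes $O(\log m)$ bits. The welfare of a run lies in $[0,n(k+2)]$. By Chebyshev's inequality, with probability at least $\frac23$ the average welfare differs from $F(v)$ by less than $1$.

For $k\geq6$ the two bounds of Lemma \ref{lem-gap} differ by at least $2$, so this estimate decides disjointness. Proposition \ref{prop-disj} now gives
\[
3n^2(k+2)^2\bigl(C+O(n\log m)\bigr)=\Omega\Bigl(\frac B{n\log n}\Bigr),
\]
and hence $C=2^{\Omega(m^{1/3})}$. The matching upper bound on the ratio is the $O(\frac{\log m}{\log\log m})$-approximation mechanism of \cite{DFK10}.
\end{proof}

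\end{document}
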